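\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\T}{\mathcal T}
\newcommand{\V}{\mathcal V}
\newcommand{\Y}{\mathcal Y}
\newcommand{\HH}{{\rm H}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Piercing arrangements]{On the number of points needed to pierce an arrangement: a $(p,q)$-theorem from $d$-wise intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\A=(A_1,\ldots,A_n)$ be a family of non-empty open sets, or of non-empty compact sets, in $\R^d$. Suppose that every intersection of at most $d$ of the sets has sum of Betti numbers at most $b$. We prove that $\A$ satisfies the Hadwiger--Debrunner $(p,q)$-theorem for all $p\geq q\geq d+1$: if among any $p$ of the sets some $q$ have a common point, then $\A$ can be pierced by $C(d,b,p)$ points. We also prove that $\A$ has weak $\eps$-nets of size bounded in terms of $d$, $b$ and $\eps$. Both results hold in manifolds and in cell complexes of dimension $d$. Earlier topological $(p,q)$-theorems restrict the intersections of arbitrarily many sets, in a way that already fails for semi-algebraic sets. Our theorem contains the $(p,q)$-theorems for convex sets, for good covers, for hyperplane transversals and for compact definable sets. The main tool is a homological dichotomy theorem, which gives weak nets without a selection lemma and without a bound on the VC-dimension.
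\end{abstract}
\maketitle

\section{Introduction}

A recurring principle in the study of arrangements in $\R^d$ is that global properties of a large family of sets are governed by its sub-families of size about $d$. Helly's theorem is the oldest instance. Basu \cite{Basu08} proved homotopical forms of this principle, and used them to count the homotopy types in a parametrized family of definable arrangements.

In this paper we establish the principle for the number of points needed to pierce an arrangement. The model result is the $(p,q)$-theorem for convex sets, conjectured by Hadwiger and Debrunner \cite{HD} and proved by Alon and Kleitman \cite{AK}. It has been extended in two directions. One covers families in which \emph{all} intersections are topologically simple. The other covers families of bounded VC-dimension, such as definable families. The first excludes complements of balls and the second excludes convex sets. Convex and definable families do share one property: an intersection of \emph{a few} members has bounded Betti numbers. We show that this property is enough.

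We begin with the definitions. Homology and cohomology have coefficients in $\F_2$, and $[n]=\{1,\ldots,n\}$.

\subsection{Arrangements of Bounded Topological Complexity}
An \emph{arrangement} in a space $X$ is a finite sequence $\A=(A_1,\ldots,A_n)$ of non-empty subsets of $X$, with repetitions allowed. For $S\subset[n]$ we write $\A_S=\bigcap_{i\in S}A_i$, with $\A_\emptyset=X$.

\begin{definition}[$(d,b)$-arrangements]\label{def:arr}
Let $d,b\geq1$. Suppose that one of the following holds.
\begin{enumerate}
\item[(a)] $X$ is a finite CW-complex of dimension at most $d$, and the $A_i$ are sub-complexes.
\item[(b)] $X$ is a $d$-manifold, and the $A_i$ are open.
\item[(c)] $X$ is a closed $d$-manifold, and the $A_i$ are closed.
\end{enumerate}
We call $\A$ a \emph{$(d,b)$-arrangement} if
\begin{equation}\label{eqn:hyp}
\dim\HH^*(\A_S)\leq b\qquad\text{for all }S\subset[n]\text{ with }\#S\leq d.
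\end{equation}
In case (c) we use \v{C}ech cohomology.
\end{definition}

Compact subsets of $\R^d$ fall under (c), with $X$ the $d$-sphere. Compact convex sets, unions of a bounded number of them, and open good covers all give $(d,b)$-arrangements with $b$ independent of $n$. So do the fibers of a fixed compact set definable in an o-minimal structure over $\R$, by Hardt's triviality theorem.

\subsection{Transversals and the $(p,q)$-property}
\begin{definition}
The \emph{transversal number} $\tau(\A)$ is the least size of a subset of $X$ which meets every $A_i$. We say that $\A$ has the \emph{$(p,q)$-property} if every $p$-element subset of $[n]$ contains a $q$-element subset $S$ with $\A_S\neq\emptyset$.
\end{definition}

\subsection{Main Results}
The first theorem asserts that weak $\eps$-nets of bounded size exist.

\begin{theorem}\label{the:net}
For all $d,b\geq1$ and $\eps>0$ there is a constant $C=C(d,b,\eps)$ with the following property. If $\A$ is a $(d,b)$-arrangement in $X$, and $\mu$ is a Borel probability measure on $X$ with $\mu(A_i)\geq\eps$ for all $i$, then $\tau(\A)\leq C$.
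\end{theorem}

The second is the $(p,q)$-theorem.

\begin{theorem}\label{the:pq}
For all $d,b\geq1$ and $p\geq q\geq d+1$ there is a constant $C=C(d,b,p)$ such that every $(d,b)$-arrangement $\A$ with the $(p,q)$-property has $\tau(\A)\leq C$.
\end{theorem}

In case (c), both theorems extend to infinite families by compactness. Our proof uses an ultraproduct and gives no explicit value for the constants.

\begin{remark}[sharpness]
Hyperplanes in general position show that $q\geq d+1$ is necessary. Moreover, no single value $s\in\{0,\ldots,d\}$ of $\#S$ can be omitted from \eqref{eqn:hyp}. To see this, let $X$ be the order complex of the poset of subsets of $[n]$ whose size is at most $d+1$ and different from $s$. Let $A_i$ be the sub-complex spanned by the subsets containing $i$. Then $\dim X=d$, and $\A_S$ is a cone or is empty unless $\#S=s$. Any $d+1$ of the sets meet and no $d+2$ do, so $\tau(\A)\geq n/(d+1)$.
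\end{remark}

We give two geometric consequences.

\begin{corollary}\label{cor:complements}
Let $p\geq q\geq d+1$, and let $\A$ be an arrangement in $\R^d$ in which each set is the complement of a union of at most $s$ closed convex sets. If $\A$ has the $(p,q)$-property, then $\tau(\A)\leq C(d,s,p)$.
\end{corollary}

\begin{corollary}\label{cor:flats}
Let $0\leq k<\ell$, $d=(k+1)(\ell-k)$ and $p\geq q\geq d+1$. Consider a finite family of non-empty compact subsets of $\R^\ell$. Suppose that, for every non-empty sub-family of at most $d$ sets, the space of $k$-flats meeting all of them has \v{C}ech cohomology of total dimension at most $b$. If among any $p$ of the sets some $q$ are met by one $k$-flat, then there are $C(\ell,b,p)$ flats of dimension $k$ whose union meets every set.
\end{corollary}

For convex sets and $k=\ell-1$ the topological hypothesis holds automatically, and we recover the theorem of Alon and Kalai \cite{AlonKalai} on hyperplane transversals. For lines and convex sets in $\R^3$ there is no $(p,q)$-theorem \cite{AKMM}. By Corollary \ref{cor:flats}, counterexamples with $q\geq5$ must contain sub-families of at most four sets whose spaces of transversals have unbounded Betti numbers.

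\section{Background}
We describe the two existing approaches to $(p,q)$-theorems and their relation to our results.

\subsection{Families all of whose intersections are simple}
The proof of Alon and Kleitman has two parts. The fractional Helly theorem and linear programming duality produce a measure for which all the sets are heavy. The weak $\eps$-net theorem \cite{ABFK} then produces the transversal. Alon, Kalai, Matou\v{s}ek and Meshulam \cite{AKMM} showed that both parts work for any set system such that \emph{the system of all intersections of its members} has a fractional Helly property. They deduced the $(p,q)$-theorem for good covers.

Building on \cite{GPPTW} and \cite{HL}, Pat\'akov\'a \cite{Patakova} replaced contractibility by a bound on the Betti numbers. Goaoc, Holmsen and Pat\'akov\'a then improved the range of $q$. Their theorem concerns spaces with a forbidden homological minor, and includes the following.

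\begin{theorem}\cite{GHP}\label{the:GHP}
Let $\A$ be an arrangement of sub-complexes of a finite simplicial complex in $\R^{2k}$. Suppose that $\dim\HH_e(\A_S)\leq b$ for all $e<k$ and all non-empty $S\subset[n]$. If $\A$ has the $(p,q)$-property with $p\geq q>2k$, then $\tau(\A)$ is bounded in terms of $k$, $b$ and $p$.
\end{theorem}

Avvakumov, Bin and Goaoc \cite{ABG} extended this method to Betti numbers which grow sufficiently slowly with $\#S$.

\begin{remark}
Theorem \ref{the:GHP} restricts only the Betti numbers below the middle dimension, so it is not contained in Theorem \ref{the:pq}. On the other hand, its method passes through \cite{AKMM} and cannot apply to $(d,b)$-arrangements. For example, closed arcs in a circle form $(1,2)$-arrangements, but every finite subset of the circle is an intersection of arcs. So the intersections have no fractional Helly property.
\end{remark}

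\subsection{Definable families}
For $n$ sets drawn from a fixed definable family in $\R^d$, the number of cells of the arrangement, and the sum of their Betti numbers, are $O(n^d)$ \cite{Basu10}. Matou\v{s}ek \cite{Matousek} proved that such a bound on the \emph{number of cells} implies the $(p,q)$-theorem for $q\geq d+1$. Here the transversal comes from the $\eps$-net theorem for bounded VC-dimension \cite{HW}. This route is also closed to us, since convex sets and their complements have unbounded VC-dimension when $d\geq2$. In particular, neither approach gives Corollary \ref{cor:complements}.

Kalai and Meshulam proposed polynomial growth of Betti numbers as a homological substitute for bounded VC-dimension, and formulated conjectures about the fractional Helly property in this setting (see \cite{BK,ABG}). Theorem \ref{the:net} is the counterpart of the $\eps$-net theorem in that program.

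\begin{remark}
A fractional Helly property for the family itself implies neither of our theorems. Consider all subsets of $[N]$ whose complement has fewer than $N/q$ elements. Any $q$ of them meet, and every sub-family has a point lying in more than a fraction $1-1/q$ of its members. Nevertheless the transversal number is at least $N/q$. The main difficulty is to pass from piercing most of the sets to piercing all of them.
\end{remark}

\section{A Topological Dichotomy Theorem}
In this section we show that a $(d,b)$-arrangement either has a small transversal or contains a bounded configuration of sets with many empty intersections.

\subsection{Topological Preliminaries}
Let $\A$ be a $(d,b)$-arrangement. We write
\[
\Omega=\{\sigma\subset[n]\mid\A_\sigma\neq\emptyset\},\qquad U_i=\{\sigma\in\Omega\mid i\notin\sigma\}.
\]
Thus $\Omega$ is the nerve, $U_i$ plays the role of the complement of $A_i$, and $\tau(\A)$ is the least number of members of $\Omega$ covering $[n]$. Let $\LL_k$ be the collection of sets obtained by unions and intersections from $\Omega$ and at most $k$ of the $U_i$.

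\subsubsection{Labelled Complexes}
\begin{definition}
A \emph{labelled complex} is a chain complex $Z$ of $\F_2$-vector spaces, zero in negative degrees, with a decomposition $Z=\bigoplus_{\sigma\in\Omega}Z^\sigma$ into graded subspaces such that
\[
\partial Z^\sigma\subset\bigoplus_{\sigma'\subset\sigma}Z^{\sigma'}.
\]
If $W\subset\Omega$ is closed under taking subsets, then $Z|W=\bigoplus_{\sigma\in W}Z^\sigma$ is a sub-complex, and we denote the quotient by $Z/W$. For $S\subset[n]$ we put $Z_S=Z/\bigcup_{i\in S}U_i$. This quotient consists of the summands with $\sigma\supset S$.
\end{definition}

Note that $Z|(W\cup W')=Z|W+Z|W'$ and $Z|(W\cap W')=(Z|W)\cap(Z|W')$.

\begin{lemma}\label{lem:model}
There are a labelled complex $D$ and a class $z\in\HH_d(D)$ such that:
\begin{enumerate}
\item $\HH_e(D_S)\cong\HH^{d-e}(\A_S)$ for all $e$ and all $S\subset[n]$;
\item the image of $z$ in $\HH_d(D_S)$ is non-zero whenever $\A_S\neq\emptyset$.
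\end{enumerate}
\end{lemma}

\begin{proof}
We treat the three cases of Definition \ref{def:arr}.

(a) Let $D$ be the cellular cochain complex of $X$, with cochains of degree $d-e$ placed in degree $e$. Give the cochain dual to a cell $c$ the label $\{i\mid c\subset A_i\}$. Then $D_S$ is the cochain complex of $\A_S$, and we take $z=1$.

(b) The same construction with singular simplices gives a complex $D'$ with all the required properties, except that it is non-zero in negative degrees. Write its differential as $\partial_0+\partial_1$, where $\partial_0$ preserves labels and $\partial_1$ strictly decreases them. By the theorem on small simplices, $(D'^\sigma,\partial_0)$ computes the cohomology of the pair
\[
\Bigl(\A_\sigma,\ \A_\sigma\cap\bigcup_{i\notin\sigma}A_i\Bigr).
\]
A pair of open subsets of a $d$-manifold has no cohomology above degree $d$. So $D^\sigma=\HH_*(D'^\sigma,\partial_0)$ vanishes in negative degrees.

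Choose, label by label, a strong deformation retraction of $(D',\partial_0)$ onto $D=\bigoplus D^\sigma$, with inclusion $\iota$, projection $\pi$ and homotopy $h$. The sum $\Gamma=\sum_{k\geq0}(\partial_1h)^k\partial_1$ is finite. By the homological perturbation lemma \cite{Brown}, $\pi\Gamma\iota$ is a differential on $D$, and the maps $\iota+h\Gamma\iota$, $\pi+\pi\Gamma h$, $h+h\Gamma h$ form a deformation retraction of $(D',\partial_0+\partial_1)$ onto $D$. All these maps send the label $\sigma$ to labels contained in $\sigma$. Hence they induce compatible homotopy equivalences $D'_S\simeq D_S$, and (1) and (2) pass from $D'$ to $D$.

(c) Cover $X$ by the open sets $O_x=X\setminus\bigcup_{i:\,x\notin A_i}A_i$, for $x\in X$. Let $D$ be spanned by the singular simplices lying in some $O_x$. Label a simplex by the set of $i$ such that it meets $A_i$; this set belongs to $\Omega$. By the theorem on small simplices and Poincar\'e--Lefschetz duality \cite[Section 6.2]{Spanier},
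\[
\HH_e(D_S)\cong\HH_e(X,X\setminus\A_S)\cong\HH^{d-e}(\A_S).
\]
We take $z$ to be the fundamental class.
\end{proof}

\begin{lemma}\label{lem:finite}
For $W\in\LL_k$, the dimension of $\HH_*(D|W)$ is bounded in terms of $d$, $b$ and $k$.
\end{lemma}

\begin{proof}
For disjoint $S,T\subset[n]$, let $D_{S,T}$ be the sub-quotient of $D$ formed by the labels which contain $S$ and miss $T$.

We first bound $\dim\HH_*(D_S)$ by induction on $\#S$. For $\#S\leq d$ the bound is $b$. For $\#S>d$ consider
\[
0\to D_{\emptyset,S}\to D\to\bigoplus_{T\subset S,\ \#T=1}D_T\to\bigoplus_{T\subset S,\ \#T=2}D_T\to\cdots\to D_S\to0.
\]
This sequence is exact. Indeed, its part with label $\sigma$ is the identity of $D^\sigma$ if $\sigma\cap S=\emptyset$, and otherwise is $D^\sigma$ tensored with the augmented cochain complex of the simplex $\sigma\cap S$. Splitting it into short exact sequences gives
\[
\dim\HH_e(D_S)\leq\dim\HH_{e-\#S}(D_{\emptyset,S})+\sum_{T\subsetneq S}\dim\HH_*(D_T).
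\]
For $e\leq d$ the first term on the right vanishes, and for $e>d$ the left side vanishes. This completes the induction.

The exact sequences $0\to D_{S,T\cup\{i\}}\to D_{S,T}\to D_{S\cup\{i\},T}\to0$ now bound $\dim\HH_*(D_{S,T})$ in terms of $d$, $b$ and $\#(S\cup T)$. Finally, suppose that $W$ is formed from the $U_i$ with $i\in I$. Filter $D|W$ by $\#(\sigma\cap I)$. The associated graded complex is a direct sum of complexes $D_{S,I\setminus S}$ with distinct $S\subset I$, and the lemma follows.
\end{proof}

\subsubsection{Arrays and Binary Trees}
Fix an integer $m\geq2$.

\begin{definition}
An \emph{array of height $j$} is a map $x:[m]^j\to[n]$. \emph{Binary trees of height $j$} are subsets of $[m]^j$, defined inductively. The only one of height $0$ is the singleton $[m]^0$. Those of height $j+1$ are the sets
\[
(\{a\}\times t)\cup(\{a'\}\times t'),
\]
where $1\leq a<a'\leq m$ and $t,t'$ are binary trees of height $j$. For an array $x$ and a binary tree $t$ of the same height, we put $V_t(x)=\bigcup_{w\in t}U_{x(w)}$.
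\end{definition}

Both main theorems rest on the following result.

\begin{theorem}\label{the:dichotomy}
There is a constant $C=C(d,b,m)$ with the following property. If $\A$ is a $(d,b)$-arrangement with $\tau(\A)>C$, then there is an array $x$ of height $d$ such that
\[
\bigcap_{w\in t}A_{x(w)}=\emptyset\qquad\text{for every binary tree $t$ of height $d$.}
\]
\end{theorem}

For $d=1$ the conclusion is that $m$ of the sets are pairwise disjoint. For unions of a bounded number of intervals this is a theorem of Gy\'arf\'as and Lehel \cite{GL}. We borrow from their work the idea of shrinking several hard-to-pierce families so as to remove one kind of intersection at a time.

\subsection{Proof of Theorem \ref{the:dichotomy}}
If $\tau(\A)$ is very large, then any few labels lie in a single $U_i$. So one $U_i$ carries any few prescribed homology classes of degree $0$. We show by induction that a union of $2^j$ of the $U_i$ can carry any few prescribed classes of degree at most $j$. For $j=d$, such a union carries $z$, and the corresponding sets $A_i$ then have no common point.

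\subsubsection{Passing to an Ultraproduct}
Suppose that the theorem fails for some $d,b,m$. Take a sequence of $(d,b)$-arrangements without the required array whose transversal numbers tend to infinity. Form their ultraproduct, together with the complexes of Lemma \ref{lem:model}, along a non-principal ultrafilter. We keep the notation $[n],\Omega,U_i,\LL_k,D,z$ for the resulting objects.

An object is \emph{internal} if it is an ultraproduct of objects of the same kind. Until the end of this section, \emph{finite} has its standard meaning, and $j,k,s$ are standard integers. We use the transfer principle and countable saturation (see \cite{Goldblatt}). The latter states that a decreasing sequence of non-empty internal sets has non-empty intersection. In particular, an internal function whose values are all finite integers has a finite upper bound.

By the choice of the sequence,
\begin{equation}\label{eqn:weiss}
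\text{every finite subset of $\Omega$ is contained in some $U_i$.}
\end{equation}
Put $\LL=\bigcup_k\LL_k$. By Lemma \ref{lem:finite}, $\HH_*(D|W)$ is finite for every $W\in\LL$.

\subsubsection{Tests and Large Sets}
The induction needs a supply of complexes besides $D$. For a labelled complex $Z$ and $W_1,\ldots,W_k\in\LL$, let
\[
K(Z;W_1,\ldots,W_k)=\ker\Bigl(\bigoplus_{a=1}^kZ|W_a\longrightarrow Z\Bigr),
\]
where the map is the sum. Since the sum preserves labels, this is a labelled complex.

\begin{definition}[tests]
Let $\T_0$ consist of $D$ and, for each $\sigma\in\Omega$, the complex $\F_2$ placed in degree $0$ with label $\sigma$. Let $\T_s$ consist of the members of $\T_{s-1}$ and of all complexes
\[
Z\oplus Z',\qquad Z|W_1,\qquad K(Z;W_1,\ldots,W_k),
\]
with $Z,Z'\in\T_{s-1}$, $1\leq k\leq s$ and $W_a\in\LL_s$. A \emph{test} is a member of some $\T_s$.
\end{definition}

Each $\T_s$ is internal. For every test $Z$ and every $W\in\LL$, the group $\HH_*(Z|W)$ is finite. This follows by induction on $s$ from the exact sequence
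\[
0\to K(Z;W_1,\ldots,W_k)|W\to\bigoplus_aZ|(W_a\cap W)\to Z|\bigcup_a(W_a\cap W)\to0.
\]
Consequently $\HH_*(Z)$ and $\HH_*(Z/W)$ are finite as well.

\begin{definition}[large sets]
A set $V\in\LL$ \emph{$j$-captures} a test $Z$ if $\HH_e(Z|V)\to\HH_e(Z)$ is onto for all $e\leq j$. An array $x$ of height $j$ \emph{captures} $Z$ if $V_t(x)$ $j$-captures $Z$ for every binary tree $t$ of height $j$. A set of arrays of height $j$ is \emph{large} if every test is captured by one of its members, and \emph{small} otherwise.
\end{definition}

\begin{lemma}\label{lem:large}
For arrays of a fixed height the following hold.
\begin{enumerate}
\item A finite union of small sets is small. In particular, a large set remains large after finitely many small sets are removed.
\item If $P_0\supset P_1\supset\cdots$ are large and internal, then $\bigcap_sP_s$ contains a large internal set.
\end{enumerate}
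\end{lemma}

\begin{proof}
An array captures a direct sum if and only if it captures each summand. This gives (1). For (2), let $\mathcal Q_s$ be the set of internal subsets $B\subset P_s$ such that every test in $\T_s$ is captured by a member of $B$. The sets $\mathcal Q_s$ are internal and decreasing, and $P_s\in\mathcal Q_s$. By saturation they have a common element.
\end{proof}

Our goal is the following statement.

\begin{proposition}\label{prop:large}
For every $j\geq0$, the set of all arrays of height $j$ is large.
\end{proposition}

The inductive step uses three lemmas. In all three, we fix $j\geq0$ and a test $Z$, and arrays and binary trees have height $j$.

\subsubsection{Cycles Carried by Finitely Many Sets}
The first lemma says that a large family generates homology one degree above the range that it captures. The proof is an acyclic carrier argument on the chain complex of a homotopy co-limit. As in \cite{Basu08}, the point is that cells of low dimension in a homotopy co-limit involve only a few of the sets.

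\begin{lemma}\label{lem:short}
Let $B$ be a large internal set of arrays, $t$ a binary tree, and $\theta$ a non-zero linear form on $\HH_{j+1}(Z)$. Then there are finitely many $x_1,\ldots,x_k\in B$ such that $\theta$ does not vanish on the image of $\HH_{j+1}\bigl(Z|\bigcup_aV_t(x_a)\bigr)$.
\end{lemma}

\begin{proof}
Let $\V=\{V_t(x)\mid x\in B\}$. Let $\Y_k$ be the internal set of unions of at most $k$ members of $\V$, and let $\Y=\bigcup_k\Y_k$, directed by inclusion. By saturation there is a finite $\beta$ with $\dim\HH_*(Z|V)\leq\beta$ for all $V\in\V$.

\emph{Step 1.} For $0\leq e\leq j$ put
\[
M_e=\varinjlim_{Y\in\Y}\HH_e(Z|Y).
\]
Given $Y\in\Y$, some $V\in\V$ $j$-captures the test $Z|Y$. Every class of $\HH_e(Z|Y)$ then comes from $Z|(Y\cap V)$, so the image of $\HH_e(Z|Y)$ in $M_e$ lies in that of $\HH_e(Z|V)$. Thus $M_e$ is a directed union of subspaces of dimension at most $\beta$, and $\dim M_e\leq\beta$.

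\emph{Step 2.} Regard $M=\bigoplus_{e\leq j}M_e$ as a complex with zero differential. Choose $Y_0\in\Y$ and a linear map $\iota:M\to Z|Y_0$ sending each class to a cycle which represents it. As $M$ is finite, $\iota$ is internal. Let $Z^+$ be the mapping cone of $\iota:M\to Z$, so that
\[
Z^+_e=Z_e\oplus M_{e-1},\qquad\partial(c,v)=(\partial c+\iota v,0).
\]
For $Y\in\Y$, let $Z^+(Y)\subset Z^+$ be the cone of $\iota:M\to Z|(Y\cup Y_0)$. We claim the following.
\begin{enumerate}
\item[(i)] Every $(j+1)$-cycle of $Z^+(Y)$ lies in $Z|(Y\cup Y_0)$.
\item[(ii)] For every $k$ there is a finite $k'$ such that each $Y\in\Y_k$ lies in some $Y'\in\Y_{k'}$ for which $\HH_e(Z^+(Y))\to\HH_e(Z^+(Y'))$ is zero for all $e\leq j$.
\end{enumerate}
If $(c,v)$ is a cycle as in (i), then $\iota v$ bounds in $Z|(Y\cup Y_0)$, and so $v=0$. For (ii), the exact sequence of the cone gives $\varinjlim_Y\HH_e(Z^+(Y))=0$ for $e\leq j$. Since each $\HH_e(Z^+(Y))$ is finite, a suitable $Y'\in\Y$ exists for each $Y$. Saturation makes $k'$ uniform over $\Y_k$.

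\emph{Step 3.} Let $N$ be the internal Mayer--Vietoris complex of $\V$ with coefficients in $Z$. It is the internal direct sum of the \emph{pieces}
\[
N_{T,e}=\Bigl(Z|\bigcap_{V\in T}V\Bigr)_e,\qquad\emptyset\neq T\subset\V,
\]
where $N_{T,e}$ has degree $\#T-1+e$. The differential is the sum of $\partial:N_{T,e}\to N_{T,e-1}$ and, if $\#T\geq2$, of the inclusions $N_{T,e}\to N_{T\setminus\{V\},e}$ for $V\in T$. Let $\pi:N\to Z$ be the inclusion on the pieces with $\#T=1$, and zero on the others.

The one-dimensional tests in $\T_0$ show that $\V$ covers $\Omega$. So the members of $\V$ containing a given label form a non-empty simplex. By the usual Mayer--Vietoris argument and transfer, $\pi$ induces an isomorphism in homology.

\emph{Step 4.} For $e=0,\ldots,j$ we construct an internal linear map $h:N_e\to Z^+_{e+1}$ and a finite number $k_e$ such that
\[
\partial h=\pi+h\partial,
\]
and such that $h$ maps each piece of degree $e$ into $Z^+(Y)$ for some $Y\in\Y_{k_e}$, depending on the piece. We start with $h=0$ in degree $-1$ and $k_{-1}=0$.

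Suppose that $h$ is defined below degree $e$, where $e\leq j+1$, and put $\psi=\pi+h\partial$ on $N_e$. Then $\partial\psi=\pi\partial+(\pi+h\partial)\partial=0$. The boundary of a piece of degree $e$ lies in a sum of at most $e+2$ pieces. Hence $\psi$ maps each piece into the cycles of $Z^+(Y)$ for some $Y\in\Y_k$, where $k=1+(e+2)k_{e-1}$. If $e\leq j$, these cycles bound in $Z^+(Y')$ for some $Y'\in\Y_{k'}$, by (ii). By transfer we can choose, internally, a linear lift of $\psi$ through $\partial$ to $Z^+(Y')$ on each piece. This defines $h$ in degree $e$, with $k_e=k'$.

\emph{Step 5.} Take $e=j+1$. By (i), $\psi$ maps each piece into the cycles of $Z|Y$ for some $Y\in\Y$. If the lemma were false, the internal linear form $u\mapsto\theta[\psi(u)]$ would vanish on every piece, and hence on $N_{j+1}$. But every class in $\HH_{j+1}(Z)$ is represented by $\pi(u)=\psi(u)$ for some cycle $u\in N_{j+1}$. This contradicts $\theta\neq0$.
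\end{proof}

\subsubsection{Gluing Linear Forms}
\begin{definition}[marked sets]
A \emph{marked set} is a pair $(V,\lambda)$, where $V\in\LL$ and $\lambda$ is a linear form on $\HH_{j+1}(Z/V)$. Its \emph{trace} is the pull-back of $\lambda$ to $\HH_{j+1}(Z)$. Marked sets $(V_1,\lambda_1),\ldots,(V_k,\lambda_k)$ are \emph{compatible} if a single linear form on $\HH_{j+1}(Z/\bigcup_aV_a)$ pulls back to every $\lambda_a$.
\end{definition}

Compatible marked sets have a common trace, and it vanishes on the image of $\HH_{j+1}(Z|\bigcup_aV_a)$.

\begin{lemma}\label{lem:glue}
Suppose that $(V',\lambda')$ is compatible with each of the marked sets $(V_1,\lambda_1),\ldots,(V_k,\lambda_k)$ separately, and that $V'$ $j$-captures $K=K(Z;V_1,\ldots,V_k)$. Then $(V_1,\lambda_1),\ldots,(V_k,\lambda_k)$ are compatible.
\end{lemma}

\begin{proof}
We must show that $\sum_a\lambda_a$ vanishes on the kernel of
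\[
\bigoplus_a\HH_{j+1}(Z/V_a)\longrightarrow\HH_{j+1}\Bigl(Z/\bigcup_aV_a\Bigr).
\]
An element of the kernel is represented by chains $u_a\in Z_{j+1}$ with $\partial u_a\in Z|V_a$ and $\sum u_a=\sum w_a+\partial v$, where $w_a\in Z|V_a$. Add $w_a$ to each $u_a$, and add $\partial v$ to $u_1$. The classes do not change, and now $\sum u_a=0$.

The tuple $(\partial u_a)_a$ is then a $j$-cycle of $K$, so it is homologous in $K$ to a cycle of $K|V'$. That is, there are $h_a\in Z|V_a$ with $\sum h_a=0$ and $\partial(u_a+h_a)\in Z|V'$. Replace $u_a$ by $u_a+h_a$. The classes and the relation $\sum u_a=0$ are preserved, and each $u_a$ is now also a cycle of $Z/V'$. Compatibility with $(V',\lambda')$ gives $\lambda_a[u_a]=\lambda'[u_a]$. Hence $\sum\lambda_a[u_a]=\lambda'[\sum u_a]=0$.
\end{proof}

\subsubsection{Separating Two Large Sets}
\begin{lemma}\label{lem:separate}
Let $B,B'$ be large internal sets of arrays, and let $t,t'$ be binary trees. Let
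\[
\xi(x)=(V_t(x),\lambda(x))\quad(x\in B),\qquad\xi'(y)=(V_{t'}(y),\lambda'(y))\quad(y\in B')
\]
be internal families of marked sets, and suppose that all $\xi(x)$ have the same trace $\theta\neq0$. Then there are large internal sets $E\subset B$ and $E'\subset B'$ such that, for every $x\in E$, the set of $y\in E'$ with $\xi'(y)$ compatible with $\xi(x)$ is small.
\end{lemma}

\begin{proof}
For $x\in B$ define the internal sets
\begin{align*}
\Gamma(x)&=\{y\in B\mid\xi(y)\text{ is compatible with }\xi(x)\},\\
\Gamma'(x)&=\{y\in B'\mid\xi'(y)\text{ is compatible with }\xi(x)\}.
\end{align*}
Every large set has a member capturing $K(Z;V_t(x_1),\ldots,V_t(x_k))$. So Lemma \ref{lem:glue} gives:
\begin{itemize}
\item[$(*)$] if $\bigcap_{a=1}^k\Gamma(x_a)$ or $\bigcap_{a=1}^k\Gamma'(x_a)$ is large, then $\xi(x_1),\ldots,\xi(x_k)$ are compatible.
\end{itemize}
Let $P_s$ be the internal set of $x\in B$ such that every test in $\T_s$ is captured by a member of $\Gamma'(x)$. Then $P=\bigcap_sP_s$ is the set of $x$ for which $\Gamma'(x)$ is large.

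If $B\setminus P_s$ is large for some $s$, take $E=B\setminus P_s$ and $E'=B'$.

If $B\setminus\Gamma(x_0)$ is large for some $x_0\in P$, take $E=B\setminus\Gamma(x_0)$ and $E'=\Gamma'(x_0)$. For $x\in E$, the set $\Gamma'(x)\cap\Gamma'(x_0)$ is small by $(*)$, as required.

Suppose that neither case occurs. Then every $P_s$ is large, and Lemma \ref{lem:large} gives a large internal set $B_0\subset P$. For any $x_1,\ldots,x_k\in B_0$ the sets $B\setminus\Gamma(x_a)$ are small, so $\bigcap_a\Gamma(x_a)$ is large. By $(*)$, the form $\theta$ vanishes on the image of $\HH_{j+1}(Z|\bigcup_aV_t(x_a))$. This contradicts Lemma \ref{lem:short}, applied to $B_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:large}]
Let $j=0$ and let $Z$ be a test. Every chain of degree $0$ is a cycle, so the finite group $\HH_0(Z)$ is spanned by the classes of finitely many chains, each with a single label. By \eqref{eqn:weiss} these labels lie in one $U_i$, which therefore $0$-captures $Z$.

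Now assume the proposition for $j$, and let $Z$ be a test. We construct an array of height $j+1$ which captures $Z$.

By saturation, there is a finite bound $L$ on the number of linear forms on $\HH_{j+1}(Z/V_t(x))$, valid for all $x$ and $t$ of height $j$. List the corresponding marked sets as $\xi_{t,1}(x),\ldots,\xi_{t,L}(x)$, internally in $x$ and with repetitions allowed. The arrays which do not capture $Z$ form a small set, and there are only finitely many possible traces. By Lemma \ref{lem:large} there is therefore a large internal set $B$ of arrays, all capturing $Z$, on which each $\xi_{t,l}(x)$ has a constant trace $\theta_{t,l}$.

Start with $B_1=\cdots=B_m=B$. Go through the finitely many choices of $a<a'$, $(t,l)$ and $(t',l')$ with $\theta_{t,l}\neq0$. For each choice, apply Lemma \ref{lem:separate} to $\xi_{t,l}$ on $B_a$ and $\xi_{t',l'}$ on $B_{a'}$, and replace $B_a,B_{a'}$ by the resulting subsets. The conclusion of the lemma persists when the sets are shrunk further.

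Now choose $x_1\in B_1,\ldots,x_m\in B_m$ in this order. By avoiding finitely many small sets at each step, we ensure that
\begin{equation}\label{eqn:incompatible}
\xi_{t,l}(x_a)\text{ and }\xi_{t',l'}(x_{a'})\text{ are incompatible whenever }a<a'\text{ and }\theta_{t,l}\neq0.
\end{equation}
Define an array of height $j+1$ by $x(a,w)=x_a(w)$.

The set attached to $x$ and a binary tree of height $j+1$ has the form $V=V_t(x_a)\cup V_{t'}(x_{a'})$ with $a<a'$. It $j$-captures $Z$, because $V_t(x_a)$ does. Suppose that $\HH_{j+1}(Z|V)\to\HH_{j+1}(Z)$ is not onto. Then $\HH_{j+1}(Z)\to\HH_{j+1}(Z/V)$ is non-zero, so some linear form on $\HH_{j+1}(Z/V)$ has non-zero trace. Its pull-backs make $V_t(x_a)$ and $V_{t'}(x_{a'})$ into compatible marked sets with non-zero trace, contrary to \eqref{eqn:incompatible}. So $x$ captures $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{the:dichotomy}]
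By Proposition \ref{prop:large}, some array $x$ of height $d$ captures $D$. Let $t$ be a binary tree of height $d$, and put $S=x(t)$. The class $z$ comes from $\HH_d(D|V_t(x))$, so its image in the homology of $D/V_t(x)=D_S$ is zero. By Lemma \ref{lem:model}, $\A_S=\emptyset$. By transfer, such an array exists in some member of the original sequence, which is a contradiction.
\end{proof}

\section{Proofs of the Main Theorems}
\subsection{Summary of the main ideas}
Theorem \ref{the:dichotomy} produces $m^d$ sets, and we show that no point lies in more than a fraction $d/m$ of them. For large $m$ this is impossible if all the sets are heavy, which proves Theorem \ref{the:net}. For Theorem \ref{the:pq} we also need to know that, in such a family, few $(d+1)$-tuples intersect. We obtain this from a truncated Mayer--Vietoris complex twisted by generic linear forms.

\subsection{Two Counting Lemmas}
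\begin{lemma}\label{lem:depth}
If $x$ is an array as in Theorem \ref{the:dichotomy}, then each point of $X$ lies in $A_{x(w)}$ for at most $dm^{d-1}$ values of $w\in[m]^d$.
\end{lemma}

\begin{proof}
It suffices to show that a set $Q\subset[m]^j$ containing no binary tree has at most $jm^{j-1}$ elements. For $j=0$, the set $Q$ is empty. In height $j+1$, at most one of the $m$ slices $\{w\mid(a,w)\in Q\}$ contains a binary tree. By induction, $\#Q\leq m^j+m\cdot jm^{j-1}=(j+1)m^j$.
\end{proof}

The second lemma is an auxiliary inequality of fractional Helly type, of the kind anticipated by Kalai and Meshulam. It is not needed for Theorem \ref{the:net}. The use of generic linear algebra to bound face numbers goes back to Stanley \cite{Stanley} and Kalai \cite{Kalai}.

\begin{lemma}\label{lem:count}
Let $\A=(A_1,\ldots,A_n)$ be a $(d,b)$-arrangement, and let $r=\max_{\sigma\in\Omega}\#\sigma$. Then $\Omega$ has at most $(d+1)\,b\,r\,n^d$ members of size $d+1$.
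\end{lemma}

\begin{proof}
Let $\Bbbk$ be an infinite field of characteristic $2$, and let $D$ be as in Lemma \ref{lem:model}. Put $G^\sigma_e={\rm Hom}(D^\sigma_{d-e},\Bbbk)$, and give $G=\bigoplus_\sigma G^\sigma$ the transposed differential. Then $G$ vanishes above degree $d$. Each $G_S=\bigoplus_{\sigma\supset S}G^\sigma$ is a sub-complex, dual to $D_S$. Hence $\dim_\Bbbk\HH_*(G_S)\leq b$ for $\#S\leq d$, and $\HH_0(G_S)\neq0$ for $S\in\Omega$.

Let $R_k$ be the space of forms of degree $k$ in $r$ variables over $\Bbbk$. Choose $\ell_1,\ldots,\ell_n\in R_1$, any $r$ of which are linearly independent. Consider
\[
\mathcal K=\bigoplus_{\#S\leq d+1}(G_S\otimes R_{d+1-\#S})[S],
\]
where the formal symbol $[S]$ raises degrees by $\#S$, with differential
\[
(c\otimes f)[S]\longmapsto(\partial c\otimes f)[S]+\sum_{i\in S}(c\otimes\ell_if)[S\setminus\{i\}].
\]

Filter $\mathcal K$ by the size of the label of $c$. The summand with label $\sigma$ of the associated graded complex is $G^\sigma$ tensored with a homogeneous part of the Koszul complex of $(\ell_i)_{i\in\sigma}$. These forms are independent, so the Koszul complex has homology only at $S=\emptyset$. It follows that $\mathcal K$ has no homology above degree $d$.

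Let $\mathcal K'$ be the sub-complex formed by the terms with $\#S\leq d$. The exact sequence of the pair gives an injection
\[
\bigoplus_{\#S=d+1}\HH_0(G_S)=\HH_{d+1}(\mathcal K/\mathcal K')\hookrightarrow\HH_d(\mathcal K').
\]
The dimension of the left side is at least the number to be bounded. Filtering $\mathcal K'$ by $\#S$, and using $\dim R_k\leq r^k$ and $r\leq n$, we get
\[
\dim\HH_d(\mathcal K')\leq\sum_{s=0}^d\binom ns\,b\,r^{d+1-s}\leq(d+1)\,b\,r\,n^d.\qedhere
\]
\end{proof}

\subsection{Conclusion of the Proofs}
\begin{proof}[Proof of Theorem \ref{the:net}]
Take an integer $m\geq2$ with $m>d/\eps$. If $\tau(\A)$ exceeds the constant of Theorem \ref{the:dichotomy}, then Lemma \ref{lem:depth} gives
\[
\eps m^d\leq\sum_{w\in[m]^d}\mu(A_{x(w)})\leq dm^{d-1},
\]
which is false.
\end{proof}

\begin{proof}[Proof of Theorem \ref{the:pq}]
We may assume that $q=d+1$. Put $p'=d(p-1)+1$, and choose an integer $m\geq p'$ with
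\[
m>b\,d\,(d+1)^{d+2}\binom{p'}{d+1}.
\]
Suppose that $\tau(\A)$ exceeds the constant of Theorem \ref{the:dichotomy}, and let $x$ be the resulting array. Then $(A_{x(w)})_{w\in[m]^d}$ is a $(d,b)$-arrangement of $N=m^d$ sets. By Lemma \ref{lem:depth}, no point lies in more than $dN/m$ of them.

On any $p'$ elements of $[m]^d$, the map $x$ either takes $p$ distinct values or takes one value $d+1$ times. In both cases $d+1$ of the corresponding sets have a common point. By double counting, at least $\binom N{d+1}/\binom{p'}{d+1}$ of the $(d+1)$-tuples intersect. Lemma \ref{lem:count} now gives
\[
\Bigl(\frac N{d+1}\Bigr)^{d+1}\leq\binom N{d+1}\leq\binom{p'}{d+1}(d+1)\,b\,\frac{dN}m\,N^d,
\]
contrary to the choice of $m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:complements}]
The complement of a closed convex set $F\subset\R^d$ is empty, contractible, or homotopy equivalent to a sphere. Hence $\dim\HH_*(\R^d,\R^d\setminus F)\leq1$. By the relative Mayer--Vietoris sequence and induction, this dimension is at most $2^k-1$ when $F$ is a union of $k$ closed convex sets. So $\A$ is a $(d,2^{ds})$-arrangement of open sets, and Theorem \ref{the:pq} applies.
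\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:flats}]
Let $X$ be the Grassmannian of $k$-flats in $\R{\rm P}^\ell$, a closed $d$-manifold. The flats meeting a given compact subset of $\R^\ell$ form a closed subset of $X$. Apply case (c) of Theorem \ref{the:pq}, with $b$ replaced by $\max(b,\dim\HH^*(X))$.
\end{proof}

\begin{remark}
We check that the topological hypothesis of Corollary \ref{cor:flats} is automatic for hyperplanes and compact convex sets. The hyperplanes missing each of $s$ given sets form a disjoint union of at most $2^{s-1}$ contractible open sets, one for each way of separating the sets that occurs. The Mayer--Vietoris sequence therefore bounds the homology of the space of hyperplanes which miss at least one of $s\leq d$ given sets. Duality then bounds the cohomology of its complement, the space of common transversals.
\end{remark}

\end{document}
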